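\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\de}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

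\title[Doubling minimal hypersurfaces]{Doubling minimal hypersurfaces with constant nonlocal mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that classical minimal hypersurfaces generate hypersurfaces with constant nonlocal (or fractional) mean curvature, for every fixed order $\a\in(0,1)$. Around any closed minimal hypersurface which is nondegenerate up to isometries, in any closed Riemannian manifold, we construct thin layers whose boundary has constant nonlocal mean curvature. Their thickness can be prescribed outside a very sparse set of resonant values. Conversely, such layers can only collapse to minimal hypersurfaces. In $\R^3$ we obtain triply periodic surfaces of infinite genus, modelled on the Schwarz surfaces and on the gyroid, and in $S^3$ we obtain surfaces of every genus. The phenomenon has no counterpart for the classical mean curvature.
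\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge2$ and $\a\in(0,1)$. The nonlocal mean curvature (NMC) of an open set $E\subset\R^N$ with $C^2$ boundary is
\begin{equation}\label{eq:H}
H_E(P)=PV\int \big(1_{E^c}(Q)-1_E(Q)\big)K(P,Q)\,dQ\qquad\text{for }P\in\de E,
\end{equation}
where $K(P,Q)=|P-Q|^{-N-\a}$. It is the first variation of the fractional perimeter of Caffarelli, Roquejoffre, and Savin \cite{CRS}. We call $E$ a CNMC set if $H_E$ is constant.

Bounded CNMC sets are balls \cite{CFSW,CFMN}. Unbounded ones have been found by deforming the elementary solutions. Cylinders give Delaunay type surfaces \cite{CFSW,CFW1}, and slabs give multiply periodic graphs \cite{MNT}. From the ball, Cabr\'e, Fall, and Weth \cite{CFW2} obtained periodic lattices of near-spheres. Periodic sets of revolution have also been constructed variationally \cite{DDDV,CCM}. In all these examples the boundary components are topologically as simple as spheres, cylinders or hyperplanes.

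Classical constant mean curvature surfaces, in contrast, can have very complicated topology \cite{Kap}, and one would like to know whether the nonlocal theory is as rich. When $\a$ is close to $1$, it is possible to start from classical surfaces. This is how D\'avila, del Pino, and Wei \cite{DDW} found the nonlocal catenoid; see \cite{CDSV,DDSV} for surfaces with several sheets in that regime. For general $\a$, the helicoid has zero NMC \cite{CDP}, and Caselli, Florit-Simon, and Serra \cite{CFS} have produced nonlocal minimal hypersurfaces in every closed manifold by min-max methods, which do not prescribe the shape or the topology. To our knowledge, no method was available to construct CNMC hypersurfaces of prescribed complicated topology for a given $\a$.

In this paper we provide one. We show that, for each fixed $\a$, the CNMC equation contains the \emph{classical} minimal surface equation as a large scale limit, and that every nondegenerate closed minimal hypersurface gives rise to exact solutions.

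It is natural to work in a closed connected Riemannian manifold $\cM$ of dimension $N$. As in \cite{CFS}, the NMC is then defined by \eqref{eq:H} with
\[
K(P,Q)=c_{N,\a}\int_0^\infty h_t(P,Q)\,t^{-1-\a/2}\,dt .
\]
Here $h_t$ is the heat kernel, and $c_{N,\a}$ is such that this formula gives $|P-Q|^{-N-\a}$ in $\R^N$. For a flat torus $\R^N/\mathscr L$ we have $K=\sum_{p\in\mathscr L}|P-Q+p|^{-N-\a}$. Hence CNMC sets of the torus are exactly the $\mathscr L$-periodic CNMC sets of $\R^N$.

Let $\G\subset\cM$ be a smooth, closed, connected, embedded and two-sided hypersurface with unit normal $\nu$. We use Fermi coordinates $(x,z)\mapsto\exp_x(z\nu(x))$. Given small functions $u_-<u_+$ on $\G$, we write $u=(u_+,u_-)$ and consider the layer
\[
E_u=\{(x,z)\,:\,u_-(x)<z<u_+(x)\}.
\]
If $\G$ is minimal, its Jacobi operator is $J=-\Delta_\G-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu)$. We say that $\G$ is \emph{nondegenerate} if every element of $\ker J$ is the normal component of a Killing field of $\cM$. Finally, we let
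\begin{equation}\label{eq:lambda}
a=\int_{\R^{N-1}}(1+|\xi|^2)^{-\frac{N+\a}2}d\xi\qquad\text{and}\qquad\lambda_\e=\frac{2a}{\a}\,\e^{-\a}.
\end{equation}
The number $\lambda_\e$ is the NMC of a Euclidean slab of width $\e$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $N\ge2$ and $\a\in(0,1)$, and let $\G\subset\cM$ be minimal and nondegenerate. Fix integers $k,m\ge2$. Then there exist $C,\e_0>0$, a set $\cI\subset(0,\e_0)$, and functions $u^\e_\pm\in C^k(\G)$ for $\e\in\cI$, with the following properties:
\begin{itemize}
\item[(i)] $|(0,\e)\setminus\cI|\le C\e^m$ for all $\e<\e_0$.
\item[(ii)] For every $\e\in\cI$, the layer $E_{u^\e}$ has constant nonlocal mean curvature $\lambda_\e$.
\item[(iii)] $\|u_+^\e+u_-^\e\|_{C^k}\le C\e^{1+\a}$ and $\|u_+^\e-u_-^\e-\e\|_{C^k}\le C\e^{2+\a}$.
\end{itemize}
In particular, $\de E_{u^\e}$ consists of two hypersurfaces isotopic to $\G$.
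\end{theorem}

The minimality of $\G$ is necessary, even for a much weaker kind of convergence.

\begin{proposition}\label{pr:converse}
Let $E_{u^j}$ be CNMC layers over a hypersurface $\G$. Assume that $u^j_\pm\to0$ in $C^1(\G)$, and that $(u^j_+-u^j_-)/\e_j\to1$ uniformly for some numbers $\e_j\to0$. Then $\G$ is minimal.
\end{proposition}

Theorem \ref{th:main} allows us to transfer known existence results for minimal hypersurfaces to the nonlocal setting.

\begin{corollary}\label{co:main}
Let $\a\in(0,1)$.
\begin{itemize}
\item[(i)] Let $\G\subset\R^3$ be the Schwarz P surface, the Schwarz D surface, or the gyroid. For all $r>0$ outside a set of finite measure, there is a connected, triply periodic CNMC set in $\R^3$ which has the NMC of the slab of width one. Its boundary consists of two normal graphs over $r\G$ of heights $\pm\frac12+O(r^{-\a})$, each of infinite genus.
\item[(ii)] For every $g\ge0$, the round sphere $S^3$ contains CNMC sets bounded by two surfaces of genus $g$.
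\item[(iii)] Let $3\le N\le7$, and let the metric of $\cM$ be $C^\infty$-generic. For every integer $\ell$, all $\lambda>0$ outside a set of finite measure are the NMC of at least $\ell$ distinct CNMC sets.
\end{itemize}
\end{corollary}

\begin{remark}
(i) The result is purely nonlocal. A graph over $\G$ which is uniformly close to $\G$ cannot have large constant classical mean curvature, as one sees at its highest and lowest points. In Theorem \ref{th:main} the large value $\lambda_\e$ comes from the interaction of the two sheets, which are not joined by necks.

(ii) The values $\e\notin\cI$ correspond to resonances, described below. We do not know whether the theorem holds for all small $\e$, or for degenerate $\G$.

(iii) Nondegeneracy is only needed within a symmetry class, and $\G$ may be one-sided. In the latter case the CNMC hypersurface is connected; see Remark \ref{re:sym}.
\end{remark}

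Let us outline the proof. A layer of thickness $\e$ behaves like an elastic film. The sum of the equations on its two sheets fixes the thickness, while their difference is, to leading order, a multiple of the classical mean curvature. This leads to approximate solutions of any order in $\e$.

The implicit function theorem, which is the tool of \cite{CFW2}, cannot be applied to them. A slab is unstable under variations of its thickness with wavelength larger than a multiple of $\e$. As a result, eigenvalues of the linearized operator keep crossing zero as $\e\to0$. We follow the scheme that Malchiodi and Montenegro \cite{MM} devised for resonant concentration problems: one combines approximate solutions of very high order with spectral gaps of polynomial size. Mahmoudi, Mazzeo, and Pacard \cite{MMP} used it to construct classical constant mean curvature tubes around minimal submanifolds of codimension at least two, and their theorem is the closest local relative of ours.

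The main point here is to obtain the gaps for a nonlocal system in which the resonant modes are coupled to bending modes, whose eigenvalues are small as well. We do so through two sign properties of the kernel. A mixed second difference of $K$ across the layer is positive. Together with the nondegeneracy of $\G$, this shows that eigenfunctions with very small eigenvalue have almost no bending component. In addition, the attraction between the sheets decreases with their distance, and this forces such eigenvalues to increase rapidly with $\e$.

The paper is organized as follows. Section 2 contains the functional setting and the statements of two properties of the NMC operator over layers. In Section 3 we state the spectral gap, Theorem \ref{th:gap}, and deduce the results above. The properties of the nonlinear operator are proved in Section 4, and the spectral gap in Section 5.

\section{Preliminaries and functional analytic formulation of the problem}

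We write $n=N-1$ and $\s=N+\a$, and $d$ for the distance in $\cM$. The letters $c,C$ denote positive constants independent of $\e$, which is always small. The indices $i,j\in\{+,-\}$ are identified with $\pm1$.

\begin{lemma}\label{le:K}
We have $K=A\,d^{-\s}+R$, where $A$ and $R$ are smooth on $\cM\times\cM$, $A\ge0$ is supported close to the diagonal, and $A=1+O(d^2)$. Moreover, for $P\in\de E$,
\begin{equation}\label{eq:Hfp}
H_E(P)=\lim_{\eta\to0}\Big(\frac{|S^{N-1}|}{\a}\,\eta^{-\a}-2\int_{E\setminus B_\eta(P)}K(P,Q)\,dQ\Big).
\end{equation}
\end{lemma}

\begin{proof}
As $t\to0$, the heat kernel vanishes to infinite order away from the diagonal. Near the diagonal it has the expansion $(4\pi t)^{-N/2}e^{-d^2/4t}\sum_l a_lt^l$, which may be differentiated, with smooth $a_l$ and $a_0=1+O(d^2)$; see \cite[Chapter 2]{BGV}. Since $\s/2$ is not an integer, $\int_0^1t^{l-1-\s/2}e^{-d^2/4t}dt$ is a multiple of $d^{2l-\s}$ plus an entire function of $d^2$. The times $t\ge1$ contribute a smooth function. The first statement follows by Borel summation.

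Next,
\[
\int_{\cM\setminus B_\eta}K=c_{N,\a}\int_0^\infty\Big(1-\int_{B_\eta}h_t\Big)t^{-1-\a/2}dt .
\]
The difference between $\int_{B_\eta}h_t$ and its Euclidean counterpart is $O(\min\{t,1\})$, uniformly in $\eta$, and tends to $0$ with $\eta$. By dominated convergence, $\int_{\cM\setminus B_\eta}K=|S^{N-1}|\eta^{-\a}/\a+o(1)$. This gives \eqref{eq:Hfp}.
\end{proof}

In particular, the positive function $K$ is comparable to $d^{-\s}$. Let $P_\a(E)=\int_E\int_{E^c}K$, and let $Z$ be a smooth vector field with flow $\varphi_s$. If $\de E$ is of class $C^2$, then
\begin{equation}\label{eq:fv}
\int_{\de E}H_E\,\langle Z,\nu_E\rangle=\frac{d}{ds}\Big|_{s=0}P_\a(\varphi_s(E))=\int_E\int_{E^c}K_Z ,
\end{equation}
where $K_Z=(Z_P+Z_Q)K+(\Div Z(P)+\Div Z(Q))K=O(d^{-\s})$. This is elementary if $K$ is smoothly truncated near the diagonal, and the general case follows by removing the truncation.

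From now on $\G$ is minimal and nondegenerate, unless stated otherwise. We write the volume element of $\cM$ as $\omega(x,z)\,dx\,dz$, so that $\omega(x,0)=1$. Let $H_i(u)(x)$ be the NMC of $E_u$ at $(x,u_i(x))$. Let $\Pi$ be the $L^2$-orthogonal projection onto $\ker J$, and let $\gamma=a/(1-\a)$. We shall solve the system
\begin{equation}\label{eq:E}
\cE_i(u):=i\,\omega(\cdot,u_i)\big(H_i(u)-\lambda_\e\big)+\gamma\e^{1-\a}\,\Pi\,\frac{u_++u_-}2=0,\qquad i=\pm.
\end{equation}
The last term compensates for the isometries, and it will vanish on our solutions.

We need two descriptions of $\cE=(\cE_+,\cE_-)$. The first is precise in $\e$ but loses derivatives. We write
\[
u_\pm=v\pm\frac\e2w,\qquad U=(v,w),\qquad U_0=(0,1),
\]
and we define
\[
\cG_\e(U)=\Big(\e^{\a-1}\big(\cE_+(u)+\cE_-(u)\big),\ \e^{\a}\big(\cE_+(u)-\cE_-(u)\big)\Big).
\]
Let $\cU\subset C^\infty(\G)^2$ be a small $C^1$-neighborhood of $U_0$. We call a family of maps $\cR_\e:\cU\to C^\infty(\G)^2$ \emph{controlled} if for every $l$ there is $l'$ with the following property. As maps from the $C^{l'}$ norm to the $C^l$ norm, $\cR_\e$ and $\e\de_\e\cR_\e$ are twice continuously differentiable in $U$, and they and these derivatives are bounded on bounded sets, uniformly in $\e$.

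\begin{proposition}\label{pr:exp}
We have $\cG_\e=\cG_0+\e^{1+\a}\cR_\e$, where $\cG_0$ does not depend on $\e$, and $\cG_0$ and $\cR_\e$ are controlled. Moreover, $\cG_0(U_0)=0$ and
\begin{equation}\label{eq:DG}
D\cG_0(U_0)[\dot v,\dot w]=\big(2\gamma(J+\Pi)\dot v+T\dot w,\ -4a\,\dot w\big)
\end{equation}
for some continuous linear operator $T$ on $C^\infty(\G)$.
\end{proposition}

The second description does not lose derivatives but is crude in $\e$. We fix $\beta\in(\a,1)$ and set
\[
X=C^{k+1,\beta}(\G)^2\qquad\text{and}\qquad Y=C^{k,\beta-\a}(\G)^2 .
\]

\begin{proposition}\label{pr:hol}
The map $\cE$ is smooth from the ball $\{\|u-(\frac\e2,-\frac\e2)\|_X<\frac\e4\}$ to $Y$. There is $\tau>0$, independent of $\e$, such that in this ball $\|D^2\cE(u)\|\le\e^{-\tau}$, the operator $D\cE(u):X\to Y$ is Fredholm of index zero, and
\begin{equation}\label{eq:sch}
\|f\|_X\le\e^{-\tau}\big(\|D\cE(u)f\|_Y+\|f\|_{L^2}\big)\qquad\text{for all }f\in X.
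\end{equation}
\end{proposition}

Both propositions are proved in Section 4.

\section{Completion of the proof of the main results}

We begin with the approximate solutions.

\begin{lemma}\label{le:app}
For every integer $M$ there is a family $U_\e\in\cU$, of class $C^1$ in $\e$, such that in every $C^l$ norm
\begin{equation}\label{eq:app}
U_\e-U_0=O(\e^{1+\a}),\qquad\e\de_\e U_\e=O(\e^{1+\a}),\qquad\cG_\e(U_\e)=O(\e^M).
\end{equation}
\end{lemma}

\begin{proof}
Since $J+\Pi$ is elliptic, self-adjoint and injective, $L=D\cG_0(U_0)$ is an isomorphism of $C^\infty(\G)^2$ by \eqref{eq:DG}. We set $U^0=U_0$ and $U^{p+1}=U^p+\Delta^p$, where $\Delta^p=-L^{-1}\cG_\e(U^p)$. By Proposition \ref{pr:exp} and induction, each $U^p$ satisfies the first two estimates in \eqref{eq:app}. Moreover,
\[
\cG_\e(U^{p+1})=\int_0^1\big(D\cG_\e(U^p+s\Delta^p)-L\big)\Delta^p\,ds .
\]
The operator in parentheses is $O(\e^{1+\a})$ from $C^{l'}$ to $C^l$. Hence $\cG_\e(U^p)=O(\e^{(p+1)(1+\a)})$ in every $C^l$ norm, and we take $U_\e=U^M$.
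\end{proof}

We denote by $\bar u=\bar u^\e$ the pair $(u_+,u_-)$ which corresponds to $U_\e$. The next result is the heart of the construction. It is proved in Section 5.

\begin{theorem}\label{th:gap}
For all $M$ and $m\ge2$ there is a set $\cI\subset(0,\e_0)$ which satisfies $|(0,\e)\setminus\cI|\le C\e^m$ for $\e<\e_0$, and such that
\[
\|f\|_{L^2}\le\e^{-m-n}\|D\cE(\bar u^\e)f\|_{L^2}\qquad\text{for all }\e\in\cI\text{ and }f\in X.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\theta=\tau+m+n+1$. This number does not depend on $M$, so we may choose $M\ge3\theta+2$. Then $\|\cE(\bar u)\|_Y\le C\e^{3\theta+1}$. For small $\e\in\cI$, Proposition \ref{pr:hol} and Theorem \ref{th:gap} show that $D\cE(\bar u):X\to Y$ is invertible, with inverse of norm at most $\e^{-\theta}$. Consider the map
\[
f\mapsto f-D\cE(\bar u)^{-1}\cE(\bar u+f)
\]
on the ball $\{\|f\|_X\le\e^{2\theta}\}$. Its Lipschitz constant is at most $\e^{\theta-\tau}$, and its value at $0$ has norm at most $C\e^{2\theta+1}$. Thus it has a fixed point $f$, and $u=\bar u+f$ solves \eqref{eq:E}. Estimate (iii) follows from \eqref{eq:app}.

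It remains to show that $\psi=\Pi(u_++u_-)$ vanishes. By nondegeneracy, there is a Killing field $Z$ with normal component $\psi$ on $\G$. As $\ker J$ has finite dimension, we can choose it with $\|Z\|_{C^1}\le C\|\psi\|_{L^2}$. The flow of $Z$ preserves $P_\a$ and the volume. Hence \eqref{eq:fv} and \eqref{eq:E} give
\begin{align*}
0=\int_{\de E_u}(H_{E_u}-\lambda_\e)\langle Z,\nu_{E_u}\rangle
&=-\frac\gamma2\e^{1-\a}\sum_i\int_\G\psi\;(dz-du_i)\big(Z(x,u_i(x))\big)\,dx\\
&=-\gamma\e^{1-\a}(1+O(\e))\|\psi\|_{L^2}^2 .
\end{align*}
Therefore $\psi=0$ and $H_\pm(u)=\lambda_\e$.
\end{proof}

\begin{remark}\label{re:sym}
Let $G$ be a finite group of isometries which preserve $\G$, possibly exchanging its sides. It acts linearly on the pairs $(u_+,u_-)$ by moving the layers. Suppose only that the $G$-invariant Jacobi fields, viewed as normal vector fields, come from Killing fields, and let $\Pi$ be the projection onto them. All the operators in this paper commute with $G$. Hence the proof applies to invariant functions, and it gives $G$-invariant layers.

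If $\G$ is one-sided, its preimage in a suitable double cover of $\cM$ is two-sided, and we take for $G$ the deck group. The kernel $K$ of $\cM$ is the sum over $G$ of the kernel of the cover. Thus the layers descend to CNMC sets of $\cM$ with connected boundary.
\end{remark}

\begin{proof}[Proof of Corollary \ref{co:main}]
(i) These surfaces descend to embedded minimal surfaces of genus three in flat tori, whose only Jacobi fields are the translations \cite{Ross,ES}. We apply Theorem \ref{th:main} with $m=2$, lift the layer to $\R^3$, and dilate it by $r=1/\e$. The excluded values of $r$ in $[2^l,2^{l+1}]$ have measure $O(2^{(2-m)l})$, which is summable once we take $m=3$ instead.

(ii) The equator and the Clifford torus are nondegenerate. For $g\ge2$, Kapouleas and Wiygul \cite{KW} proved that the Lawson surface $\xi_{g,1}$ has nullity six, with all Jacobi fields induced by rotations.

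(iii) For a generic metric, no closed minimal hypersurface has nontrivial Jacobi fields \cite{White}. For such metrics and $3\le N\le7$, Zhou \cite{Zhou} proved that the min-max widths, which are unbounded, are areas of closed embedded two-sided minimal hypersurfaces of multiplicity one. Hence there are infinitely many connected ones. We apply Theorem \ref{th:main} with $m=3$ to $\ell$ of them. Each excludes a set of values $\lambda_\e$ of finite measure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:converse}]
Let $E=E_{u^j}$ and $\e=\e_j$, and let $\lambda$ be the NMC of $E$. By \eqref{eq:fv}, every smooth vector field $Z$ satisfies
\begin{equation}\label{eq:stat}
\e^{\a-1}\int_E\int_{E^c}K_Z=\lambda\e^\a\cdot\frac1\e\int_E\Div Z .
\end{equation}
After a dilation by $1/\e$ around any of its points, $E$ converges locally to a slab of width one parallel to $\G$, and $K_Z$ converges to the corresponding Euclidean kernel for the linear field $\nabla Z$. Since $|K_Z|\le Cd^{-\s}$, the pairs with $d<\e/\rho$ or $d>\rho\e$ contribute at most $C(\rho^{\a-1}+\rho^{-\a})$ to the left side of \eqref{eq:stat}. We may therefore pass to the limit.

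A slab of width $\ell$ has fractional perimeter $e_\a\ell^{1-\a}$ per unit area, for some $e_\a>0$. Differentiating this quantity along a linear flow, we see that the left side of \eqref{eq:stat} tends to
\[
e_\a\int_\G\big(\Div_\G Z+(1-\a)\langle\nabla_\nu Z,\nu\rangle\big).
\]
Also, $\e^{-1}\int_E\Div Z\to\int_\G(\Div_\G Z+\langle\nabla_\nu Z,\nu\rangle)$. The choice $Z=z\de_z$ near $\G$ shows that $\lambda\e^\a\to(1-\a)e_\a$. Then \eqref{eq:stat} gives $\a e_\a\int_\G\Div_\G Z=0$ for all $Z$. Hence $\G$ is minimal.
\end{proof}

\section{Regularity of the NMC operator over thin layers}

\subsection{Slicing a layer}
In this subsection $\G$ need not be minimal. For a single small function $u$ on $\G$, let $\kappa(u)$ be the classical mean curvature of its graph, that is, the divergence of its upward unit normal. Let $W(u)=|d(z-u)|$, evaluated on the graph. Then $W(u)=1+O(|\nabla u|^2)$. For $(u,w)\in\cU$ and small $\delta\ne0$, we set $P=(x,u(x))$, $Q_\delta(y)=(y,u(y)-\delta w(y))$, and
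\[
\Phi(\delta;u,w)(x)=\int_\G K(P,Q_\delta(y))\,\omega(Q_\delta(y))\,w(y)\,dy .
\]

\begin{lemma}\label{le:Phi}
For every $l$ there are $L$ and $l'$ such that
\begin{equation}\label{eq:Phi}
\Phi(\delta;u,w)=|\delta|^{-1-\a}\sum_{p<L}\delta^p\phi_p(u,w)+\Psi(\delta;u,w).
\end{equation}
Here $\phi_p$ and $\Psi$ take values in $C^l(\G)$. They are of class $C^l$ in $(u,w)\in C^{l'}$ and in $\delta$, also across $\delta=0$, with derivatives bounded on bounded sets. We have
\begin{equation}\label{eq:phi01}
\phi_0(u,w)=a\,\big(W(u)/w\big)^\a\qquad\text{and}\qquad\phi_1(0,1)=-\tfrac a2\,\kappa(0).
\end{equation}
The NMC at $P$ of the region between the graphs of $u$ and $u\mp\e w$ equals
\begin{equation}\label{eq:slice}
-2\sum_{p<L}\frac{(\pm1)^p\,\e^{p-\a}}{p-\a}\,\phi_p-2\int_0^\e\Psi(\pm\delta)\,d\delta .
\end{equation}
\end{lemma}

\begin{proof}
Write $y=\exp^\G_x\xi$, and let $\chi(\xi)$ be a radial cut-off function equal to $1$ near $0$. By Lemma \ref{le:K}, up to a smooth function of $\delta$ we have $\Phi=\int_{\R^n}\chi(\xi)F(\xi,\delta)\,d\xi$, where $F$ is $d(P,Q_\delta)^{-\s}$ times a smooth function.

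Put $(\xi,\delta)=\varrho\Theta$ with $|\Theta|=1$. The function $d(P,Q_\delta)^2$ is smooth and comparable to $\varrho^2$. Hence $|\varrho|^\s F$ is smooth in $(x,\varrho,\Theta)$ and invariant under $(\varrho,\Theta)\mapsto(-\varrho,-\Theta)$. It is a fixed smooth function of these variables and of $u(x)$, $(u(y)-u(x))/\varrho$ and $w(y)$. So it depends smoothly on $(u,w)$, with a finite loss of derivatives, and the same is true of all the terms below.

Taylor's formula in $\varrho$ gives $F=\sum_{p<L}F_p+F^{(L)}$. The term $F_p$ is smooth away from the origin, homogeneous of degree $p-\s$, and of parity $(-1)^p$. The remainder $F^{(L)}$ is as regular as we wish if $L$ is large, and it contributes to $\Psi$. By Euler's identity, $I_p(\delta)=\int\chi F_p\,d\xi$ satisfies
\[
\delta I_p'-(p-1-\a)I_p=g_p:=\int(\xi\cdot\nabla\chi)F_p\,d\xi ,
\]
and $g_p$ is smooth across $\delta=0$. Since $p-1-\a$ is not an integer, this equation has a smooth solution, of parity $(-1)^p$. Indeed, one solves term by term for the Taylor polynomial of $g_p$ of degree $p$, and for the rest $\tilde g$ one takes $\int_0^1s^{\a-p}\tilde g(s\delta)\,ds$. The difference between $I_p$ and this solution is a multiple of $\delta^p|\delta|^{-1-\a}$. This proves \eqref{eq:Phi}.

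The leading term is computed in $T_P\cM$. There the slice is a hyperplane at distance $|\delta|w/W$ from the origin, which moves with normal speed $w/W$. This gives $\phi_0$.

If $(u,w)=(0,1)$, the slices are parallel to $\G$. In normal coordinates $(\zeta,\zeta_N)$ of $\cM$ at $P$, they are given by
\[
\zeta_N=-\delta-\tfrac12\mathrm{II}(\zeta,\zeta)+O(\varrho^3),\qquad\varrho^2=|\zeta|^2+\delta^2,
\]
where $\operatorname{tr}\mathrm{II}=\kappa(0)$. Thus $d^2=\varrho^2+\delta\,\mathrm{II}(\zeta,\zeta)+O(\varrho^4)$, while $A$ and the area element are $1+O(\varrho^2)$. It follows that, for $\delta>0$,
\[
\Phi=\int_{\R^n}\Big(\varrho^{-\s}-\frac\s2\,\delta\,\mathrm{II}(\zeta,\zeta)\,\varrho^{-\s-2}\Big)d\zeta+O(1)=a\,\delta^{-1-\a}\Big(1-\frac{\kappa(0)}2\delta\Big)+O(1).
\]
Here we used $\s\int\zeta_1^2\varrho^{-\s-2}d\zeta=\int\varrho^{-\s}d\zeta$. This gives $\phi_1(0,1)$.

We prove \eqref{eq:slice} for the upper sign; the other case is the same. The region is $\{0<\delta<\e\}$. The function $F-F_0$ is integrable near the origin of $\R^N$. In the coordinates $(\xi,\delta)$, the ball $B_\eta(P)$ agrees with $\eta\mathcal O$, for a fixed ellipsoid $\mathcal O$, up to a set of measure $O(\eta^{N+1})$ on which $\varrho\ge c\eta$. Hence, by homogeneity,
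\[
\int_{\{0<\delta<\e\}\setminus B_\eta(P)}K-\int_\eta^\e\Phi\,d\delta
=\int_{\{\delta>0\}}F_0\,\big(1_{\R^N\setminus\eta\mathcal O}-1_{\{\delta>\eta\}}\big)+o(1)=c'\eta^{-\a}+o(1)
\]
for some $c'\in\R$. We insert this and \eqref{eq:Phi} into \eqref{eq:Hfp}. The multiples of $\eta^{-\a}$ must cancel, because the limit is finite. What remains is \eqref{eq:slice}.
\end{proof}

\subsection{Expansion in the thickness}

\begin{proof}[Proof of Proposition \ref{pr:exp}]
We apply \eqref{eq:slice} with $u=v\pm\e w/2$ and obtain
\begin{equation}\label{eq:AB}
\omega(\cdot,u_\pm)(H_\pm-\lambda_\e)=\e^{-\a}\cA(\pm\e,U)+\e\,\cB(\pm\e,U),
\end{equation}
where, with $u=v+sw/2$,
\[
\cA(s,U)=-2\omega(\cdot,u)\Big(\frac a\a+\sum_{p<L}\frac{s^p\phi_p(u,w)}{p-\a}\Big),\qquad
\cB(s,U)=-2\omega(\cdot,u)\int_0^1\Psi(ts;u,w)\,dt .
\]
These maps have any prescribed regularity, also across $s=0$, if $L$ is large. Omitting the variable $U$, we find that the two components of $\cG_\e$ are
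\[
\frac{\cA(\e)-\cA(-\e)}\e+\e^{1+\a}\,\frac{\cB(\e)-\cB(-\e)}\e+2\gamma\Pi v
\]
and
\[
\cA(\e)+\cA(-\e)+\e^{1+\a}\big(\cB(\e)+\cB(-\e)\big).
\]
The terms with $\cA$ are even in $\e$. Thus $\cG_\e=\cG_0+\e^{1+\a}\cR_\e$, with $\cR_\e$ controlled and
\[
\cG_0(U)=\big(2\de_s\cA(0,U)+2\gamma\Pi v,\ 2\cA(0,U)\big).
\]
By \eqref{eq:phi01}, $\cA(0,U)=\frac{2a}\a\,\omega(\cdot,v)\big((W(v)/w)^\a-1\big)$. This gives the assertions on the second component.

For the first one, fix a small $v$ and consider the set of points at distance less than $\e/2$ from its graph. It is the layer of a pair $(v,W(v))+O(\e^2)$. We apply Lemma \ref{le:Phi} with $\G$ replaced by the upper boundary of this layer, and with $(u,w)=(0,1)$. By \eqref{eq:phi01} and \eqref{eq:slice},
\[
H_+=\lambda_\e+\gamma\,\kappa(v)\,\e^{1-\a}+O(\e).
\]
Comparing with \eqref{eq:AB}, we obtain $\de_s\cA(0,(v,W(v)))=\gamma\,\omega(\cdot,v)\kappa(v)$. Since $\kappa(0)=0$, $D\kappa(0)=J$, $W(0)=1$ and $DW(0)=0$, the proposition follows.
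\end{proof}

\subsection{Estimates in H\"older spaces}

\begin{proof}[Proof of Proposition \ref{pr:hol}]
Fix a small $z_0>0$. For a single function $u$, let $\cH(u)(x)$ be the NMC of $\{-z_0<z<u\}$ at $P=(x,u(x))$. We claim that $\cH$ is smooth from a neighborhood of $0$ in $C^{k+1,\beta}(\G)$ to $C^{k,\beta-\a}(\G)$. For the round sphere and $k=0$, this is \cite[Theorem 2.1]{CFW2}.

Let $h(x,t)$ be the NMC of $\{-z_0<z<t\}$ at $(x,t)$. It is a smooth function by Lemma \ref{le:Phi}, and
\begin{equation}\label{eq:graph}
\cH(u)(x)=h(x,u(x))-2\,PV\int_\G\int_{u(x)}^{u(y)}K(P,(y,z))\,\omega(y,z)\,dz\,dy .
\end{equation}
In the principal value we may remove small balls of $\G$ instead of balls of $\cM$. Indeed, both excised regions are symmetric about $P$ to leading order, and the integrand is odd to leading order.

Only the points $y=\exp^\G_x(\rho\vartheta)$ with $|\vartheta|=1$ and $\rho\le\rho_0$, and only the term $Ad^{-\s}$ of the kernel, require attention. The substitution $z=u(x)+\rho s$ turns this part of the integral into
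\[
PV\int_0^{\rho_0}\int_{|\vartheta|=1}\rho^{-1-\a}\,F\big(x,\vartheta,\rho,u(x),q_u\big)\,d\vartheta\,d\rho,
\qquad q_u=\frac{u(y)-u(x)}\rho ,
\]
where $F$ is a fixed smooth function. For $\rho=0$ we have $q_u=du(\vartheta)$, and $F$ is then odd in $\vartheta$. Hence the last expression is a composition of the following three maps, in which $S\G$ is the unit tangent bundle and $\mathcal V=C^{k,\beta}(S\G\times[0,\rho_0])$.
\begin{itemize}
\item The map $u\mapsto(u,q_u)$. It is linear and bounded from $C^{k+1,\beta}$ to $\mathcal V^2$, since $q_u$ is an average of derivatives of $u$ along a geodesic.
\item Composition with $F$, which is smooth from $\mathcal V^2$ to $\mathcal V$.
\item The linear map $g\mapsto\iint\rho^{-1-\a}\big(g(x,\vartheta,\rho)-g(x,\vartheta,0)\big)d\vartheta\,d\rho$. It is bounded from $\mathcal V$ to $C^{k,\beta-\a}(\G)$. As in \cite[Section 4]{CFW2}, this follows from
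\[
\int_0^\infty\rho^{-1-\a}\min\{\rho,|x-x'|\}^\beta d\rho\le C|x-x'|^{\beta-\a},
\]
applied in a local trivialization to the $x$-derivatives of $g$.
\end{itemize}
This proves the claim.

By \eqref{eq:graph}, $D\cH(0)$ is the sum of multiplication by a smooth function and the operator
\[
\mathcal Pf=2\,PV\int_\G(f(x)-f(y))K(x,y)\,dy .
\]
By Lemma \ref{le:K}, $\mathcal P$ is a classical pseudodifferential operator of order $1+\a$ with positive principal symbol. It is therefore Fredholm of index zero from $C^{k+1,\beta}$ to $C^{k,\beta-\a}$, and $\|f\|_{C^{k+1,\beta}}\le C(\|\mathcal Pf\|_{C^{k,\beta-\a}}+\|f\|_{L^2})$; see \cite[Chapter 13]{Tay}.

We now return to pairs $u=(u_+,u_-)$. We have
\begin{equation}\label{eq:split}
H_+(u)(x)=\cH(u_+)(x)+2\int_\G\int_{-z_0}^{u_-(y)}K\big((x,u_+(x)),(y,z)\big)\,\omega(y,z)\,dz\,dy ,
\end{equation}
and there is a symmetric formula for $H_-$. In the ball under consideration, the kernel in \eqref{eq:split} is evaluated at points at distance at least $\e/2$. Hence the last term is a smooth function of $u\in Y$ with values in $C^{k,\beta-\a}$, and its derivatives up to order two are bounded by a power of $1/\e$. This gives the smoothness of $\cE$ and the bound for $D^2\cE$. It also shows that
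\[
D\cE(u)=\operatorname{diag}(\mathcal P,\mathcal P)+\mathcal S+\mathcal T,\qquad
\|\mathcal S\|_{X\to Y}\le C\e,\qquad\|\mathcal T\|_{Y\to Y}\le C\e^{-\tau'}
\]
for some $\tau'$. Since $X$ is compactly embedded in $Y$, the index is zero. Finally, \eqref{eq:sch} follows from the estimate for $\mathcal P$ and the interpolation inequality $\|f\|_Y\le\eta\|f\|_X+C\eta^{-C}\|f\|_{L^2}$, with $\eta=c\,\e^{\tau'}$.
\end{proof}

\section{The linearized NMC operator}

In this section we prove Theorem \ref{th:gap}. All quantities are evaluated at the approximate solution $\bar u$, and $\de_\e$ is the total derivative. We write $\|\cdot\|$ for $L^2$ norms. Double integrals are taken over $(x,y)\in\G\times\G$, and $r=d(x,y)$. We define
\[
k_{ij}(x,y)=K\big((x,\bar u_i(x)),(y,\bar u_j(y))\big)\,\omega(x,\bar u_i(x))\,\omega(y,\bar u_j(y))=k_{ji}(y,x).
\]

\subsection{The quadratic form}
We first apply $D\cE$ to a pair $(\psi,\psi)$ with $\psi$ a fixed smooth function. This is the variation $\dot v=\psi$, $\dot w=0$. By Proposition \ref{pr:exp} and \eqref{eq:app},
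\begin{equation}\label{eq:test}
D\cE_i(\psi,\psi)=\gamma\e^{1-\a}(J+\Pi)\psi+O(\e)\qquad\text{for }i=\pm,
\end{equation}
and the remainder is still $O(\e)$ after applying $\e\de_\e$.

Now let $f=(f_+,f_-)\in X$. If $f_i(x)=0$, then \eqref{eq:graph} and \eqref{eq:split} give
\[
\omega(x,\bar u_i(x))\,(DH_if)(x)=-2\sum_jj\,PV\int_\G f_j(y)k_{ij}(x,y)\,dy .
\]
In general we subtract from $f$ the constant pair $(f_i(x),f_i(x))$, and we find
\[
(D\cE_if)(x)=2\sum_jij\,PV\int_\G(f_i(x)-f_j(y))k_{ij}\,dy+c_i(x)f_i(x)+\gamma\e^{1-\a}\,\Pi\,\frac{f_++f_-}2 .
\]
Here $c_i=D\cE_i(1,1)-\gamma\e^{1-\a}\Pi1$. By \eqref{eq:test},
\begin{equation}\label{eq:c}
|c_i|+|\e\de_\e c_i|\le C\e^{1-\a}.
\end{equation}

We decompose
\[
f_\pm=b\pm q .
\]
The function $b$ bends the layer, while $q$ changes its thickness. The operator $D\cE$ is symmetric, and its quadratic form is
\begin{equation}\label{eq:Q}
\cQ_\e(f)=\sum_{i,j}ij\iint(f_i(x)-f_j(y))^2k_{ij}+\sum_i\int_\G c_if_i^2+2\gamma\e^{1-\a}\|\Pi b\|^2 .
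\end{equation}

The next lemma collects what we need to know about the kernels. Parts (c) and (d) are the two sign properties mentioned in the introduction.

\begin{lemma}\label{le:ker}
The following estimates hold on $\G\times\G$.
\begin{itemize}
\item[(a)] $cr^{-\s}\le k_{ii}\le Cr^{-\s}$ and $0<k_{+-}\le C(r+\e)^{-\s}$.
\item[(b)] $|k_{++}-k_{--}|+|\e\de_\e k_{ii}|\le C\e r^{-\s}$ and $|k_{+-}-k_{-+}|\le C\e(r+\e)^{-\s}$.
\item[(c)] $-\e\de_\e k_{+-}\ge c\,\e^{-\s}1_{\{r\le\e\}}-C\e(r+\e)^{-\s}$.
\item[(d)] $k_{++}+k_{--}-k_{+-}-k_{-+}\ge c\,r^{-\s}1_{\{r\le\e\}}-C\e^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k(z,z')=K((x,z),(y,z'))\,\omega(x,z)\,\omega(y,z')$. The left side of (d) equals
\begin{equation}\label{eq:mixed}
\int_{\bar u_-(x)}^{\bar u_+(x)}\int_{\bar u_-(y)}^{\bar u_+(y)}\de_z\de_{z'}k\,dz'\,dz .
\end{equation}
By \eqref{eq:app}, $\bar u_i$ and $\e\de_\e\bar u_i$ are $O(\e)$ in $C^1$. For $r\ge r_0$, where $r_0>0$ is any fixed number, $k$ is smooth and all the assertions follow. So we assume that $r\le r_0$ and that $r_0$ is small.

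Write $d((x,z),(y,z'))^2=(z-z')^2+S(x,y,z,z')$. The smooth function $S$ is nonnegative, because $z$ is a signed distance function, and it vanishes when $x=y$. Hence it vanishes to second order there, and all its derivatives in $(z,z')$ are $O(r^2)$. As $S=r^2$ for $z=z'=0$, we get $S=r^2(1+O(\e))$ for $|z|,|z'|\le\e$.

By \eqref{eq:app}, both $\zeta_{ij}=\bar u_i(x)-\bar u_j(y)$ and $\e\de_\e\zeta_{ij}$ are $O(\e r)$ if $i=j$, and are equal to $i\e+O(\e^2+\e r)$ if $i\ne j$. Thus the squared distance $d_{ij}^2$ between the two points in $k_{ij}$ satisfies
\begin{align*}
d_{ii}^2&=r^2(1+O(\e)),&\e\de_\e d_{ii}^2&=O(\e r^2),\\
d_{i,-i}^2&=(r^2+\e^2)(1+O(\e)),&\e\de_\e d_{i,-i}^2&=2\e^2+O(\e(r+\e)^2).
\end{align*}
The smooth factors $A$, $R$ and $\omega$ differ by $O(\e)$ from their values at $z=z'=0$, and their derivatives $\e\de_\e$ are $O(\e)$. By Lemma \ref{le:K}, this proves (a), (b) and (c).

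For (d), suppose first that $r\ge C_1\e$. We have $\de_z\de_{z'}d^2=-2+O(r^2)$ and $|\de_zd^2|+|\de_{z'}d^2|\le C(\e+r^2)$. Therefore
\[
\de_z\de_{z'}k=\s\,r^{-\s-2}\big(1+O(\e^2r^{-2}+r^2+\e)\big).
\]
This is positive if $C_1\ge1$ is large and $r_0$ is small, and so is \eqref{eq:mixed}. If instead $r\le C_1\e$, the left side of (d) is
\[
2r^{-\s}-2(r^2+\e^2)^{-\s/2}+O(\e)r^{-\s},
\]
which is at least $cr^{-\s}$.
\end{proof}

Let $[g]^2=\iint(g(x)-g(y))^2r^{-\s}$. Since $\s=n+1+\a$, this is the squared seminorm of $H^{(1+\a)/2}(\G)$. Note that $\int_\G(r+\e)^{-\s}dy\le C\e^{-1-\a}$. By (a) and \eqref{eq:c},
\begin{equation}\label{eq:gard}
\cQ_\e(f)\ge c\big([f_+]^2+[f_-]^2\big)-C\e^{-1-\a}\|f\|^2 .
\end{equation}
Thus $\cQ_\e$ is a closed form on $H^{(1+\a)/2}(\G)^2$, and it is of class $C^1$ in $\e$. The associated self-adjoint operator extends $D\cE$ and has eigenvalues $\mu_1(\e)\le\mu_2(\e)\le\cdots$. The $l$-th eigenvalue of the form $[\,\cdot\,]^2$ grows like $l^{(1+\a)/n}$. By \eqref{eq:gard} and the min-max principle,
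\begin{equation}\label{eq:weyl}
\#\{l\,:\,\mu_l(\e)\le1\}\le C\e^{-n}.
\end{equation}

\subsection{Small eigenvalues}
We first show that the eigenfunctions with small eigenvalue do not bend the layer.

\begin{lemma}\label{le:bend}
Let $f=(b+q,b-q)$ be an eigenfunction of $\cQ_\e$ with $\|f\|=1$ and eigenvalue $|\mu|\le\e$. Then $\|b\|\to0$ as $\e\to0$, uniformly among such $f$. In particular, $\|q\|\ge\frac12$ for small $\e$.
\end{lemma}

\begin{proof}
By \eqref{eq:gard},
\begin{equation}\label{eq:energy}
[f_+]^2+[f_-]^2+[q]^2\le C\e^{-1-\a}.
\end{equation}
We write $\delta b=b(x)-b(y)$ and consider the energy
\[
\cD=\e^{\a-1}\iint_{\{r\le\e\}}(\delta b)^2r^{-\s}\ \ge\ \e^{-n-2}\iint_{\{r\le\e\}}(\delta b)^2 .
\]
Let $\bar b$ be a smooth average of $b$ over balls of radius $\e$. As in \cite{BBM}, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:moll}
\|b-\bar b\|^2\le C\e^2\cD\qquad\text{and}\qquad\|\nabla\bar b\|^2\le C\cD .
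\end{equation}
Writing $b=\bar b+(b-\bar b)$, we deduce that
\begin{equation}\label{eq:mod}
\iint_{\{r\le\rho\}}(\delta b)^2\le C\rho^{n+2}(1+\cD)\qquad\text{for all }\rho\ge\e .
\end{equation}

We claim that $\cD\le C$. We test the eigenvalue equation with $(b,b)$. By \eqref{eq:Q}, \eqref{eq:c} and $|\mu|\le\e$,
\begin{align*}
\iint(\delta b)^2(k_{++}+k_{--}-k_{+-}-k_{-+})\le C\e^{1-\a}
&+\iint|\delta b|\,|q(x)-q(y)|\,|k_{++}-k_{--}|\\
&+\iint|\delta b|\,|q(x)+q(y)|\,|k_{+-}-k_{-+}| .
\end{align*}
By (d), the left side is at least $c\e^{1-\a}\cD-C\e^2$. By (b) and \eqref{eq:energy}, the part of the first integral on the right where $r\le\e$ is at most
\[
C\e\,(\e^{1-\a}\cD)^{1/2}[q]\le C\e^{1-\a}\cD^{1/2}.
\]
By (b) again, the rest of the two integrals is bounded by
\[
C\e\iint|\delta b|\,\big(|q(x)|+|q(y)|\big)(r+\e)^{-\s}.
\]
We split this integral according to the dyadic scales $\rho=2^l\e$, $l\ge0$. By the Cauchy--Schwarz inequality and \eqref{eq:mod}, it is at most
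\[
C\e\sum_\rho\rho^{-\s}\rho^{\frac{n+2}2}(1+\cD)^{1/2}\rho^{\frac n2}=C\e\,(1+\cD)^{1/2}\sum_\rho\rho^{-\a}\le C\e^{1-\a}(1+\cD)^{1/2}.
\]
Altogether $\cD\le C(1+\cD)^{1/2}$, and the claim follows.

By \eqref{eq:moll}, the functions $b$ are therefore precompact in $L^2(\G)$ along any sequence $\e\to0$. Next we test the eigenvalue equation with $(\psi,\psi)$, where $\psi$ is a fixed smooth function. By \eqref{eq:test},
\[
2\gamma\e^{1-\a}\int_\G b\,(J+\Pi)\psi=O(\e).
\]
Since $J+\Pi$ maps $C^\infty(\G)$ onto itself, $b$ tends to zero weakly, and hence strongly. The last statement follows from $2\|b\|^2+2\|q\|^2=1$.
\end{proof}

\begin{lemma}\label{le:mono}
For $f$ as in Lemma \ref{le:bend} and $\e$ small, $(\de_\e\cQ_\e)(f)\ge c\,\e^{-2-\a}$.
\end{lemma}

\begin{proof}
We differentiate \eqref{eq:Q}, keeping $f$ fixed. By (b), \eqref{eq:energy} and \eqref{eq:c}, the terms with $i=j$ and the last two terms contribute $O(\e^{-\a})$ to $\e\de_\e\cQ_\e$. The remaining terms add up to $-2\iint(f_+(x)-f_-(y))^2k_{+-}$. Hence, by (c),
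\[
\e\,(\de_\e\cQ_\e)(f)\ge c\,\e^{-\s}\iint_{\{r\le\e\}}(f_+(x)-f_-(y))^2-C\e^{-\a}.
\]
Now we use the identity
\[
2q(x)=\big(f_+(x)-f_-(y)\big)-\big(f_+(y')-f_-(y)\big)+\big(f_+(y')-f_-(x)\big).
\]
We square it, average over $y,y'\in\G\cap B_{\e/2}(x)$, and integrate in $x$. This gives
\[
\|q\|^2\le C\e^{-n}\iint_{\{r\le\e\}}(f_+(x)-f_-(y))^2 .
\]
Thus $\e\,(\de_\e\cQ_\e)(f)\ge c\,\e^{-1-\a}\|q\|^2-C\e^{-\a}$, and we conclude by Lemma \ref{le:bend}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
Let $\cI$ be the set of small $\e$ such that $|\mu_l(\e)|>\e^{m+n}$ for all $l$. The asserted inequality holds on $\cI$ by the spectral theorem. It remains to estimate the complement of $\cI$ in an interval $[\e_1/2,\e_1]$.

Since $\cQ_\e$ is a $C^1$ family of forms with a common domain, each $\mu_l$ is locally Lipschitz. At any point of differentiability, $\mu_l'(\e)=(\de_\e\cQ_\e)(f)$ for some normalized eigenfunction $f$ with eigenvalue $\mu_l(\e)$. By Lemma \ref{le:mono}, we have $\mu_l'\ge c\,\e_1^{-2-\a}$ almost everywhere on the part of $[\e_1/2,\e_1]$ where $|\mu_l|\le\e_1/2$. Consequently, the set
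\[
\{\e\in[\e_1/2,\e_1]\,:\,|\mu_l(\e)|\le\e_1^{m+n}\}
\]
is an interval of length at most $C\e_1^{m+n+2+\a}$. By \eqref{eq:weyl}, it is empty unless $l\le C\e_1^{-n}$. Hence
\[
|[\e_1/2,\e_1]\setminus\cI|\le C\e_1^{m+2+\a}.
\]
Summing over dyadic values of $\e_1$ completes the proof.
\end{proof}

\end{document}
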